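# Learning Polytopes with $d+k$ Vertices or Facets in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polytope in $\mathbb R^d$ with few facets can be estimated from polynomially many uniformly distributed points, but it has been unclear when this can be done in polynomial time. Efficient methods are available for parallelepipeds and simplices, which are affine images of a single known body. We show that any polytope with at most $d+k$ vertices can be learned to total variation error $\varepsilon$ in time $\{(d+k)/\varepsilon\}^{O(k)}$, and any polytope with at most $d+k$ facets in time $\{(d+k)/\varepsilon\}^{O(k^5)}$. The output belongs to the same class, and no separation, genericity or conditioning is assumed. The method estimates a space of polynomial vector fields from linear equations in low-order moments. For facets, these fields locate the boundary. For vertices, they determine the score of an improper density on the polar body. We also treat affine images of well-conditioned polytopes defined by sparse systems of inequalities.

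## 1 Introduction

A basic problem in unsupervised learning is to reconstruct a convex body $P\subset\mathbb R^d$ from points drawn uniformly from it. Frieze, Jerrum and Kannan (1996) gave a polynomial-time algorithm for parallelepipeds (see also Nguyen and Regev, 2009) and asked which other bodies can be learned efficiently. Some restriction is necessary, since Goyal and Rademacher (2009) showed that general convex bodies require $2^{\Omega(\sqrt d)}$ observations. They also noted that polynomially many observations suffice for polytopes with polynomially many facets, and posed the computational problem for this class. Anderson, Goyal and Rademacher (2013) solved the case of simplices, which have $d+1$ vertices and facets, and asked about other polytopes.

To our knowledge no polynomial-time algorithm has been published even for $d+2$ vertices or $d+2$ facets. The methods above rest on independent component analysis and exploit the fact that, once the data are standardised, only a rotation remains unknown. With one more vertex or facet this fails. The shape now has continuous parameters, its combinatorial type is unknown, and vertices or facets may nearly coincide.

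We solve the problem for $d+k$ vertices and for $d+k$ facets, for every fixed $k$. Our strategy is to estimate the polynomial vector fields that are tangent to the boundary, and only afterwards the boundary itself. These fields form a linear space, and integration by parts characterises them through linear equations in the moments. Further, when there are $d+k$ facets, fields of degree $k+1$ already span $\mathbb R^d$ at every interior point. A polytope with few vertices may have many facets, so there we work on the polar body. No observations from the polar body are available, but it carries an improper density whose Taylor coefficients are moments of $P$.

Several ingredients have precedents. Tangent fields are the logarithmic vector fields of Saito (1980). Estimating a score, that is the gradient of a log-density, from equations free of normalising constants is the idea behind score matching (Hyvärinen, 2005). The rational form of our improper density is known (Gravin et al., 2018; Kohn, Shapiro and Sturmfels, 2020), and its logarithm is, up to constants, the universal barrier of Nesterov and Nemirovskii (1994). The recovery of vertices from an approximate optimisation oracle was studied by Bhattacharyya, Kannan and Kumar (2023).

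Nearest to our approach, Lasserre and Putinar (2015) and Bréhard, Joldes and Lasserre (2019) used Stokes' formula to recover an algebraic boundary from exact moments. The order of the moments that they need grows with the degree of the boundary, which exceeds $d$ for any polytope. We use moments whose order does not depend on $d$, and prove error bounds that remain valid as the polytope degenerates.

Section 2 formulates the problem. Section 3 presents the estimating equations and two stability results, and Section 4 gives the learning guarantees. Section 5 concludes. All proofs are in the supplementary material.

## 2 Problem formulation

Let $d\ge2$, let $P\subset\mathbb R^d$ be a full-dimensional convex polytope, and let $X$ be uniform on $P$. We observe independent copies of $X$. The loss is the total variation distance between uniform distributions,
$$
d_{TV}(P,Q)=1-\frac{\operatorname{vol}(P\cap Q)}{\max\{\operatorname{vol}P,\operatorname{vol}Q\}}. \tag{1}
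$$
An algorithm *learns $P$ to accuracy* $\varepsilon\in(0,1)$ if, with probability at least $0.9$, it returns a polytope $Q$ with $d_{TV}(P,Q)\le\varepsilon$. As in Anderson et al. (2013), arithmetic operations and square roots of real numbers have unit cost. The running time includes reading the sample, so it also bounds the sample size. Constants in $O(\cdot)$ are absolute.

### 2.1 The limits of existing moment methods

Gravin et al. (2012) reconstruct a polytope with $m$ vertices from $O(dm)$ successive moments in each of $d+1$ directions. Lasserre and Putinar (2015) use moments of order up to three times the degree of the boundary. As Anderson et al. (2013) point out for the former method, it is unclear how to estimate such moments accurately enough from a polynomial sample, even for a simplex. Moreover, a polynomial vanishing on all facets generally has exponentially many coefficients.

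### 2.2 Round position

Write $|\cdot|$ for the Euclidean norm, $B$ for its unit ball, and $R=7d$. We call $P$ *round* if
$$B\subset P\subset RB .$$
Standardising by the mean and covariance of $d^{O(1)}$ observations makes $P$ round with probability at least $0.99$ (Lemma A.1). Since (1) is affine invariant, we take $P$ to be round in Section 3. Its moments of order at most $D$ can then be estimated to accuracy $\eta$, with probability at least $0.99$, from $d^{O(D)}\eta^{-2}$ further observations, by Chebyshev's inequality.

## 3 Inference through tangent vector fields

### 3.1 Approximate solutions of estimating equations

Both of our methods start from a linear system $Lc=0$. The vector $c$ contains the coefficients of a polynomial vector field $V_c$, and the entries of $L$ are known multiples of moments of $X$. Replacing these by sample moments gives $\hat L$. Throughout this section we suppose that $\hat L-L$ has operator norm at most $\eta$, and define
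$$
\mathcal E=\{c:|c|^2+\eta^{-2}|\hat Lc|^2\le2\}.
$$
By the triangle inequality,
$$
\{c:|c|\le1,\ Lc=0\}\subset\mathcal E\subset\{c:|c|\le2,\ |Lc|\le3\eta\}. \tag{2}
$$
Working with $\mathcal E$ avoids estimating the rank of $L$, whose singular values need not have a gap. We measure how well the estimated fields span $\mathbb R^d$ at $x$ by the *width*
$$
w(x)=\min_{|e|=1}\ \max_{c\in\mathcal E}\ e\cdot V_c(x).
$$
Since $\mathcal E$ is an ellipsoid, $w(x)^2$ is the smallest eigenvalue of an explicit $d\times d$ matrix. Comparing it with a threshold is therefore a test of positive semi-definiteness.

### 3.2 Locating the facets

Write $P=\{x:a_i\cdot x\le1\text{ for all }i\}$, with one inequality for each facet $F_i$, and set
$$\ell_i(x)=1-a_i\cdot x,\qquad N(x)=\max_i a_i\cdot x .$$
Roundness gives $1/R\le|a_i|\le1$. Let $p_i$ be the probability that the ray from the origin through $X$ leaves $P$ through $F_i$. We use the following condition.

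**Condition S$(s,K)$.** There are unit vectors $u_1,\dots,u_d$ such that each $u_j$ has $a_i\cdot u_j\ne0$ for at most $s$ indices $i$, and $\max_j|e\cdot u_j|\ge1/K$ for every unit vector $e$.

The vectors $u_j$ are unknown to the algorithm. The condition implies that there are at most $sd$ facets. Every round polytope with at most $d+k$ facets satisfies it with $s=k+1$ and $K=dR$ (Section A.7).

Let $c$ range over vector fields of degree at most $s$, and put
$$
(Lc)_\alpha=\mathbb E\big[\operatorname{div}(x^\alpha V_c)(X)\big]
$$
for all monomials $x^\alpha$ of degree at most $2s^2$. The divergence theorem gives
$$
\int_P\operatorname{div}(fV)=\sum_i\frac1{|a_i|}\int_{F_i}f\,(a_i\cdot V), \tag{3}
$$
so every field tangent to the boundary solves $Lc=0$. Proposition 1 shows that the width is bounded below inside $P$ and is small on every facet of non-negligible probability.

**Proposition 1.** *Let $P$ be round and satisfy S$(s,K)$. There is an absolute constant $C$ such that the following hold with $\Gamma=(sdK)^{Cs}$.*

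*(i) The width is $\Gamma$-Lipschitz on $RB$, and $w(x)\ge t^s/\Gamma$ whenever $N(x)\le1-t$ and $0<t\le1$.*

*(ii) Suppose that $\theta:=\eta^{1/(2s^3+1)}\le1/(2dR)$. If $p_i\ge\beta>0$, then $w(x)\le(sdK/\beta)^{Cs^2}\sqrt\theta$ for all $x\in F_i$.*

The difficulty in Part (ii) is that (3) only measures a sum over facets, in which the fluxes could cancel. The proof constructs a test polynomial of degree $O(s^2)$ that isolates a single facet.

### 3.3 An improper density on the polar body

Suppose now that $P$ has at most $m=d+k$ vertices, where $k\ge1$. Define
$$h(\xi)=\max_{x\in P}\xi\cdot x,\qquad t(\xi)=1-h(\xi),$$
and let $\ell_v(\xi)=1-v\cdot\xi$ for each vertex $v$. The polar body $P^\circ=\{\xi:t(\xi)\ge0\}$ is contained in $B$. On its interior consider
$$
M(\xi)=\mathbb E(1-\xi\cdot X)^{-d-1}.
$$
The homogeneous term of degree $j$ in its Taylor series at the origin is $\binom{d+j}{j}\mathbb E(\xi\cdot X)^j$.

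For a simplex one has $M=\prod_v\ell_v^{-1}$ (Kohn et al., 2020, Lemma 2.1). Triangulating $P$ with its own vertices gives
$$
M=\frac{A}{\prod_v\ell_v},\qquad A=\sum_T\frac{\operatorname{vol}T}{\operatorname{vol}P}\prod_{v\notin T}\ell_v, \tag{4}
$$
where $T$ runs over the simplices of the triangulation. Each product in $A$ has at most $k-1$ factors. The function $M$ is not integrable over $P^\circ$, but its score $S=\nabla\log M$ is well defined.

The vertices govern the behaviour of $S$ near the boundary of $P^\circ$, whereas low-order moments describe $M$ only near the origin. We connect the two by estimating differential equations satisfied by $M$. Let $c$ contain the coefficients of a vector field $V_c$ and a polynomial $q_c$, both of degree at most $2k$. Let $Lc$ list the Taylor coefficients of order at most $8k-1$ of
$$V_c\cdot\nabla M-q_cM .$$
This involves moments of order at most $8k$. We estimate the score by
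$$
\hat S(\xi)\in\arg\min_{y\in\mathbb R^d}\ \max_{c\in\mathcal E}\ |V_c(\xi)\cdot y-q_c(\xi)|, \tag{5}
$$
which is a least-squares problem because $\mathcal E$ is an ellipsoid.

**Proposition 2.** *Let $P$ be round with at most $m=d+k$ vertices, and suppose that $t=t(\xi)>0$.*

*(i) $|\hat S(\xi)-S(\xi)|\le m^{Ck}\,t^{-4k}\,\eta$ for an absolute constant $C$.*

*(ii) The quantity $Z(\xi)=d+1+\xi\cdot S(\xi)$ satisfies $Z(\xi)\ge1/t$, and $S(\xi)/Z(\xi)\in P$.*

Part (i) holds however close the vertices are to one another. By Part (ii), when $t$ is small $S/Z$ is a point of $P$ that nearly maximises $\xi\cdot x$. Hence the estimated score allows us to optimise linear functions over the unknown polytope.

## 4 Polynomial-time learning

Our first main result concerns vertices. The algorithm maintains a list of approximate vertices and uses (5) to check whether $P$ extends beyond a facet of their convex hull. If it does, optimising in a slightly perturbed normal direction produces a new vertex.

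**Theorem 1.** *Given $d$, $k\ge1$ and $\varepsilon$, one can learn any polytope in $\mathbb R^d$ with at most $d+k$ vertices to accuracy $\varepsilon$ in time*
$$\{(d+k)/\varepsilon\}^{O(k)} .$$
*The output is the convex hull of at most $d+k$ points.*

The algorithm uses the data only through moments of order at most $8k$. For a method based on moments, linear growth of this order in $k$ is unavoidable, since all rotations of a regular $(k+2)$-gon share their moments up to order $k+1$.

Our second main result concerns facets. The algorithm evaluates $N$ by following a ray until the width becomes small. It then recovers the vectors $a_i$ as finite differences of $N$ at fresh observations.

**Theorem 2.** *Given $d$, $s$, $K$ and $\varepsilon$, one can learn any round polytope satisfying S$(s,K)$ to accuracy $\varepsilon$ in time*
$$(sdK/\varepsilon)^{O(s^5)} .$$
*The output is defined by at most as many inequalities as $P$ has facets.*

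The following consequences do not require $P$ to be round. In each of them the algorithm is given the parameters of the class.

**Corollary 1.** *The following polytopes can be learned to accuracy $\varepsilon$ in the stated time.*

*(i) Polytopes with at most $d+k$ facets, $k\ge1$, in time $\{(d+k)/\varepsilon\}^{O(k^5)}$.*

*(ii) Centrally symmetric polytopes with at most $2(d+k)$ facets, in the same time.*

*(iii) Images under an unknown invertible affine map of an unknown polytope $P_0$, in time $(sd\kappa/\varepsilon)^{O(s^5)}$. Here each variable appears in at most $s$ of the inequalities defining $P_0$, and $P_0$ has circumradius at most $\kappa$ times its inradius.*

Part (iii) covers products of simplices, fractional matching polytopes, and order polytopes whose Hasse diagrams have bounded degree. In each of these examples $s=O(1)$ and $\kappa=d^{O(1)}$.

## 5 Discussion

We have shown that polytopes with a bounded number of vertices or facets beyond those of a simplex can be learned in polynomial time. The proofs rely on directions that are parallel to all but a few facets of $P$ or of $P^\circ$, and they never need to identify those directions.

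Our results do not settle the problem of Goyal and Rademacher (2009) for an arbitrary polynomial number of facets, because the running time is polynomial only for fixed $k$. We have also not optimised the exponents. The power $k^5$ is largely due to our treatment of nearly coincident facets, and it would be interesting to reduce it to the linear dependence obtained for vertices.

## References

Anderson, J., Goyal, N. and Rademacher, L. (2013). Efficient learning of simplices. *Conference on Learning Theory*.

Bhattacharyya, C., Kannan, R. and Kumar, A. (2023). Random separating hyperplane theorem and learning polytopes. arXiv:2307.11371.

Bréhard, F., Joldes, M. and Lasserre, J.-B. (2019). On moment problems with holonomic functions. *ISSAC*.

Brudnyi, Yu. A. and Ganzburg, M. I. (1973). On an extremal problem for polynomials in $n$ variables. *Math. USSR Izvestiya* 7.

Frieze, A., Jerrum, M. and Kannan, R. (1996). Learning linear transformations. *FOCS*.

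Goyal, N. and Rademacher, L. (2009). Learning convex bodies is hard. *Conference on Learning Theory*.

Gravin, N., Lasserre, J., Pasechnik, D. and Robins, S. (2012). The inverse moment problem for convex polytopes. *Discrete Comput. Geom.* 48.

Gravin, N., Pasechnik, D., Shapiro, B. and Shapiro, M. (2018). On moments of a polytope. *Anal. Math. Phys.* 8.

Hyvärinen, A. (2005). Estimation of non-normalized statistical models by score matching. *J. Mach. Learn. Res.* 6.

Kannan, R., Lovász, L. and Simonovits, M. (1995). Isoperimetric problems for convex bodies and a localization lemma. *Discrete Comput. Geom.* 13.

Kohn, K., Shapiro, B. and Sturmfels, B. (2020). Moment varieties of measures on polytopes. *Ann. Sc. Norm. Super. Pisa* 21.

Lasserre, J.-B. and Putinar, M. (2015). Algebraic-exponential data recovery from moments. *Discrete Comput. Geom.* 54.

Nesterov, Y. and Nemirovskii, A. (1994). *Interior-Point Polynomial Algorithms in Convex Programming*. SIAM.

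Nguyen, P. Q. and Regev, O. (2009). Learning a parallelepiped: cryptanalysis of GGH and NTRU signatures. *J. Cryptology* 22.

Saito, K. (1980). Theory of logarithmic differential forms and logarithmic vector fields. *J. Fac. Sci. Univ. Tokyo* 27.

## A Supplementary Material

Sections A.1 and A.2 collect notation and preliminary results. Sections A.3 and A.4 prove the two propositions, Sections A.5 and A.6 the two theorems, and Section A.7 the corollary.

### A.1 Notation and standard results

For a polynomial $f$, let $\|f\|$ be the sum of the absolute values of its coefficients. This norm is submultiplicative. In degree at most $D$ it is at most $(d+1)^D$ times the Euclidean norm of the coefficients. For a power series $f$, we write $f_j$ for its homogeneous term of degree $j$ and $f_{\le D}$ for its truncation at degree $D$.

Besides the Brunn–Minkowski inequality and Steiner symmetrisation, we use two published results.

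- **Kannan, Lovász and Simonovits (1995, Theorem 4.1).** If the uniform distribution on a convex body in $\mathbb R^d$ has mean $0$ and covariance $I$, then the body contains $B$ and is contained in $(d+1)B$.
- **Brudnyi and Ganzburg (1973).** If $F\subset\mathbb R^n$ is a convex body, $G\subset F$ has positive measure, and $g$ is a polynomial of degree at most $s$, then
$$\sup_F|g|\le\left(\frac{4n\operatorname{vol}F}{\operatorname{vol}G}\right)^s\sup_G|g|. \tag{6}$$

### A.2 Preliminary lemmas

**Lemma A.1 (Rounding).** *From $d^{O(1)}$ observations one can compute an affine map that makes $P$ round with probability at least $0.99$.*

*Proof.* Let $\hat\mu$ and $\hat\Sigma$ be the sample mean and covariance. Take any $T$ with $T\hat\Sigma T^{\top}=8I$ and apply $x\mapsto T(x-\hat\mu)$.

For the analysis we may assume that $X$ has mean $0$ and covariance $I$, so that $B\subset P\subset(d+1)B$. By Chebyshev's inequality, with the stated probability $|\hat\mu|\le1/2$ and $I/2\preceq\hat\Sigma\preceq2I$. The singular values of $T$ then lie in $[2,4]$. Hence the image of $P$ contains $B$ and is contained in $(4d+6)B\subset RB$. ∎

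**Lemma A.2 (A basis of maximal volume).** *Among finitely many vectors $y_l$ spanning $\mathbb R^d$, let $y_1,\dots,y_d$ maximise the absolute determinant. Let $u_1,\dots,u_d$ be the dual basis. Then $|y_l\cdot u_j|\le1$ for all $l$ and $j$, and every unit vector $e$ satisfies*
$$\max_j|e\cdot u_j|\ge\frac1{d\max_l|y_l|}.$$

*Proof.* The first claim is Cramer's rule. The second follows from $e=\sum_j(e\cdot u_j)y_j$. ∎

**Lemma A.3 (Slabs).** *If $P$ is round, $|e|=1$ and $0<b<1$, then $\mathbb P(0\le e\cdot X\le b)\le db$.*

*Proof.* Both $P$ and $P-be$ contain $(1-b)P$, so $d_{TV}(P,P-be)\le1-(1-b)^d\le db$. Apply this to the half-space $\{x:e\cdot x\ge0\}$. ∎

**Lemma A.4 (Deleting unlikely facets).** *Let $P$ be round and $H=4dR$. Suppose that $\sum_{i\notin I}p_i\le\gamma\le1/(2dH)$, and let $P_I=\{x:a_i\cdot x\le1\text{ for all }i\in I\}$. Then*
$$P_I\subset HB,\qquad \operatorname{vol}P_I\le\exp(\gamma dH)\operatorname{vol}P .$$

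*Proof.* The function $\phi(t)=\{\operatorname{vol}(P_I\cap tP)/\operatorname{vol}P\}^{1/d}$ is concave by the Brunn–Minkowski inequality, and $\phi(1)=1$. Every point of $P_I\setminus P$ lies on a ray through a facet $F_i$ with $i\notin I$. Thus
$$\phi(t)^d\le1+\gamma(t^d-1)\qquad(t\ge1),$$
and the right derivative of $\phi$ at $1$ is at most $\gamma$. By concavity, $\phi(H)^d\le\exp(\gamma dH)<2$.

Suppose that $P_I$ contains a point $x$ with $|x|=H$. Then $P_I\cap HP$ contains the segment $[0,x]$. Its projection on $x^\perp$ contains that of $P$, and so has area at least $\operatorname{vol}P/(2R)$. Its Steiner symmetral therefore contains a double cone of volume at least
$$\frac{H\operatorname{vol}P}{2Rd}=2\operatorname{vol}P,$$
which contradicts $\phi(H)^d<2$. Hence $P_I\subset HB\subset HP$, and the volume bound follows. ∎

### A.3 Proposition 1 (The width detects the boundary)

Step 1 proves Part (i). For Part (ii), Step 2 removes the facets that nearly coincide with $F_i$, and Step 3 isolates $F_i$ in the resulting polytope. Step 4 bounds the effect of the removal, and Step 5 passes from an average to a uniform bound. We write $\Lambda$ for quantities of size $(sdK)^{O(s^2)}$, which may change between occurrences.

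**Step 1: Interior points.** By (2), the fields in $\mathcal E$ are $(sd)^{O(s)}$-Lipschitz on $RB$, and hence so is $w$. The fields
$$V_j=u_j\prod_{l:\,a_l\cdot u_j\ne0}\ell_l$$
have degree at most $s$ and are tangent to every facet. Their coefficient vectors have length at most $(1+\sqrt d)^s$. By (2) and (3), $\pm V_j/(1+\sqrt d)^s\in\mathcal E$. If $N(x)\le1-t$, then every $\ell_l(x)$ is at least $t$, and so
$$w(x)\ge\frac{t^s}{K(1+\sqrt d)^s}.$$

**Step 2: Nearly coincident facets.** Fix $V=V_c$ with $c\in\mathcal E$, and fix $i$ with $p_i\ge\beta$. Choose $u$ among $u_1,\dots,u_d$ with $|a_i\cdot u|\ge1/(RK)$. The set
$$J=\{l\ne i:a_l\cdot u\ne0\}$$
has at most $s-1$ elements. Hence there is $\sigma\in\{1,\theta,\dots,\theta^{s-1}\}$ such that no distance $|a_l-a_i|$ with $l\in J$ lies in $(\theta\sigma,\sigma]$.

Delete the inequalities $l\in J$ with $|a_l-a_i|\le\theta\sigma$. Call the resulting set $P'$, and let $J'$ consist of the remaining elements of $J$. For $x\in P'$ we have
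$$N(x)\le1+\theta\sigma|x|\le1+\theta\sigma RN(x).$$
Since $d\theta\sigma R\le1/2$, it follows that
$$
P\subset P'\subset(1-\theta\sigma R)^{-1}P\subset2RB,\qquad \operatorname{vol}(P'\setminus P)\le2dR\theta\sigma\operatorname{vol}P. \tag{7}
$$
A point of $P'\setminus P$ violates a deleted inequality. Therefore
$$
0\le\ell_i\le2R\theta\sigma\quad\text{on }P'\setminus P. \tag{8}
$$

**Step 3: Isolating one facet.** Put $r=s+1$ and $g=a_i\cdot V$, and define
$$
\lambda_l=\frac{\ell_l}{|a_l-a_i|}\ \ (l\in J'),\qquad \Pi=\prod_{l\in J'}\lambda_l,\qquad \Phi=\ell_i^{\,r}\,\Pi^{r+1}g,\qquad f=\partial_u^{\,r}\Phi .
$$
The degree of $f$ is at most $(s-1)(s+2)+s\le2s^2$. We apply (3) to $P'$, whose facets $F_l'$ are of three kinds.

- For $l\in J'$, the polynomial $\Phi$ is divisible by $\ell_l^{\,r+1}$, so $f=0$ on $F_l'$.
- If $a_l\cdot u=0$, then $F_l'$ is a union of segments parallel to $u$. Each endpoint lies on a facet indexed by $J'\cup\{i\}$, where $\Phi,\partial_u\Phi,\dots,\partial_u^{r-1}\Phi$ all vanish. Integrating by parts $r$ times along each segment gives
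$$\int_{F_l'}f\,(a_l\cdot V)=(-1)^r\int_{F_l'}\Phi\,\partial_u^{\,r}(a_l\cdot V)=0,$$
because $V$ has degree less than $r$.
- On $F_i'$ we have $f=r!\,(-a_i\cdot u)^r\,\Pi^{r+1}g$.

Only $F_i'$ contributes. Now $\Pi\ge0$ on $F_i'\supset F_i$, and the area of $F_i$ is $d|a_i|p_i\operatorname{vol}P$. Letting $U$ be uniform on $F_i$, we obtain
$$
\frac1{\operatorname{vol}P}\left|\int_{P'}\operatorname{div}(fV)\right|\ge\beta(RK)^{-r}\,\mathbb E\big[\Pi(U)^{r+1}g(U)^2\big]. \tag{9}
$$

**Step 4: Bounding the flux.** We split the integral in (9) between $P$ and $P'\setminus P$.

Each $\lambda_l$ has $\|\lambda_l\|\le(1+\sqrt d)/\sigma$, and $\Phi$ contains at most $2s^2$ such factors. Hence $\|f\|\le\Lambda\sigma^{-2s^2}\le\Lambda\theta^{-2s^3}$. By (2) and the definition of $\theta$,
$$|\mathbb E\operatorname{div}(fV)(X)|\le3\eta\|f\|\le\Lambda\theta .$$

For $P'\setminus P$, set $\lambda_0=\ell_i/\sigma$ and $e_l=(a_i-a_l)/|a_i-a_l|$. Then
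$$
\lambda_l(x)=e_l\cdot x+\frac{\ell_i(x)}{|a_l-a_i|}\qquad(l\in J'). \tag{10}
$$
By (7) and (8), the affine functions $\lambda_0$ and $\lambda_l$ are bounded in absolute value by $4R$ on $P'\setminus P$. Their gradients have length at most $1/\sigma$. The field $V$ and its derivatives are bounded by $\Lambda$ on $2RB$.

Apply Leibniz's rule to $\Phi=\sigma^r\lambda_0^r\Pi^{r+1}g$. Since $\sigma\le1$, every derivative of order $j\le r+1$ along unit vectors is bounded by $\Lambda\sigma^{r-j}$ on $P'\setminus P$. Thus $|\operatorname{div}(fV)|\le\Lambda/\sigma$ there. By (7), its integral over $P'\setminus P$ is at most $\Lambda\theta\operatorname{vol}P$ in absolute value. Substituting both bounds in (9) gives
$$
\mathbb E\big[\Pi(U)^{r+1}g(U)^2\big]\le\Lambda\theta/\beta. \tag{11}
$$

**Step 5: A uniform bound on the facet.** Conditionally on the ray through $X$ meeting $F_i$, the point $X/N(X)$ has the law of $U$. On this event (10) gives
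$$\lambda_l\big(X/N(X)\big)=\frac{e_l\cdot X}{N(X)}\ge e_l\cdot X\ge0 .$$
Set $b=\beta/(2sd)$. By Lemma A.3, $\mathbb P\{\lambda_l(U)\le b\}\le db/\beta=1/(2s)$. Therefore $\Pi(U)\ge b^s$ with probability at least $1/2$.

Combining this with Markov's inequality in (11), we have
$$g^2\le\frac{4\Lambda\theta}{\beta\,b^{s(s+2)}}$$
on at least a quarter of $F_i$. Inequality (6) now yields $\sup_{F_i}|g|\le(sdK/\beta)^{O(s^2)}\sqrt\theta$. This bound holds for every $c\in\mathcal E$. Taking $e=a_i/|a_i|$ in the definition of $w$, and using $|a_i|\ge1/R$, proves Part (ii). ∎

### A.4 Proposition 2 (Estimation of the score)

We first construct enough exact solutions of the estimating equations (Step 1). We then show that approximate solutions nearly satisfy the differential equation throughout the interior of $P^\circ$ (Steps 2 and 3). Step 4 deduces Part (i), and Step 5 proves Part (ii). Here $\Lambda$ denotes quantities of size $m^{O(k)}$.

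**Step 1: Exact solutions.** Apply Lemma A.2 to the vertices, obtaining $v_1,\dots,v_d$ and the dual basis $u_1,\dots,u_d$. Then $|u_i|\le h(u_i)\le1$, and $\max_i|e\cdot u_i|\ge1/(dR)$ for every unit vector $e$.

Let $J$ be the set of the remaining vertices, of which there are at most $k$, and let $\Pi=\prod_{v\in J}\ell_v$. By (4),
$$
\|A\|,\|\Pi\|\le\Lambda,\qquad A(\xi)\Pi(\xi)\ge t^{2k-1},\qquad S=\frac{\nabla A}{A}+\sum_v\frac{v}{\ell_v}. \tag{12}
$$
Define $V_i=A\Pi\ell_{v_i}u_i$. Since $u_i\cdot v_j=0$ for $j\le d$ with $j\ne i$,
$$
q_i:=V_i\cdot S=\Pi\ell_{v_i}(u_i\cdot\nabla A)+A\Pi+A\ell_{v_i}\sum_{v\in J}(u_i\cdot v)\frac{\Pi}{\ell_v}
$$
is a polynomial. The pair $(V_i,q_i)$ has degree at most $2k$ and coefficient vector of length at most $\Lambda$. It solves $V_i\cdot\nabla M=q_iM$. By (2) and (12),
$$
w(\xi)\ge t^{2k}/\Lambda. \tag{13}
$$

**Step 2: Taylor coefficients of the residual.** Fix $(V,q)=(V_c,q_c)$ with $c\in\mathcal E$, and put
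$$
G=A\Pi\,(V\cdot S-q)=A\Pi\,M^{-1}(V\cdot\nabla M-qM).
$$
With $b=(d+1)\sqrt d\,R$ we have $M_0=1$ and $\|M_j\|\le b^j$. The recursion
$$(M^{-1})_j=-\sum_{i=1}^jM_i\,(M^{-1})_{j-i}$$
then gives $\|(M^{-1})_j\|\le(2b)^j$. Together with (2) and (12), this shows that
$$
\|G_{\le8k-1}\|\le\Lambda\eta. \tag{14}
$$
Change coordinates to $z_i=v_i\cdot\xi$, so that $\xi=\sum_iz_iu_i$. Each coordinate of $\xi$ is a linear form in $z$ of norm at most $d$. Hence (14) also holds in the coordinates $z$.

**Step 3: Extension away from the origin.** By (12), multiplication by $A\Pi$ clears every denominator of $S$ except $1-z_1,\dots,1-z_d$. All the numerators have degree at most $4k-1$. Dividing them by $1-z_i$ with remainder gives
$$
G=g^{(0)}+\sum_{i=1}^d\frac{g^{(i)}}{1-z_i},
$$
where all the $g^{(i)}$ are polynomials of degree at most $4k-1$, and $g^{(i)}$ does not involve $z_i$ for $i\ge1$.

Let $z^\alpha$ be a monomial of degree at most $4k-1$ that does not involve $z_i$. The coefficient of $z_i^{4k}z^\alpha$ in $G$ equals that of $z^\alpha$ in $g^{(i)}$, since every other summand has degree less than $4k$ in $z_i$. By (14), $\|g^{(i)}\|\le\Lambda\eta$ for $i\ge1$. Truncating the display at degree $4k-1$ then gives $\|g^{(0)}\|\le\Lambda\eta$.

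At the point $\xi$ we have $|z_i|\le R$ and $1-z_i\ge t$, so $|G|\le\Lambda\eta/t$. Dividing by $A\Pi$ yields
$$
\max_{c\in\mathcal E}|V_c(\xi)\cdot S(\xi)-q_c(\xi)|\le\Lambda\eta\,t^{-2k}. \tag{15}
$$

**Step 4: Error of the estimator.** By (5), the bound (15) also holds with $\hat S$ in place of $S$. Therefore
$$
w(\xi)\,|\hat S-S|\le\max_{c\in\mathcal E}|V_c(\xi)\cdot(\hat S-S)|\le2\Lambda\eta\,t^{-2k}.
$$
Part (i) follows from (13).

**Step 5: Behaviour near the boundary.** Write $Y(x)=1-\xi\cdot x$. Differentiating under the expectation gives
$$
MS=(d+1)\,\mathbb E\big[X\,Y(X)^{-d-2}\big],\qquad MZ=(d+1)\,\mathbb E\big[Y(X)^{-d-2}\big].
$$
Thus $S/Z$ is a weighted average of points of $P$.

Let $v$ be a vertex with $\xi\cdot v=1-t$. Then $\xi\cdot(x-v)=t-Y(x)$, and
$$
\operatorname{div}_x\{(x-v)Y^{-d-1}\}=(d+1)\,t\,Y^{-d-2}-Y^{-d-1}.
$$
By convexity, the field $(x-v)Y^{-d-1}$ has non-negative flux through every facet of $P$. Integrating over $P$ gives $tMZ-M\ge0$, which completes Part (ii). ∎

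### A.5 Theorem 1 (Polytopes with few vertices)

We construct an approximate optimisation oracle (Step 1), convert it into a procedure that returns vertices (Step 2), and apply that procedure repeatedly (Step 3).

By Lemma A.1 we may assume that $P$ is round. Set
$$
\rho=\frac{\varepsilon}{16d},\qquad b=\frac{\rho}{2dR},\qquad \gamma=\frac{b\rho}{100m^4},\qquad \delta=\frac{\rho\gamma}{4R},\qquad \tau=\frac{\delta}{8dR},
$$
and take $\eta=m^{-Ck}\tau^{4k}$, with $C$ as in Proposition 2. With probability at least $0.99$, a sample of size $(m/\varepsilon)^{O(k)}$ estimates $L$ to accuracy $\eta$. On this event, whenever $t(\xi)\ge\tau$,
$$|\hat S-S|\le1,\qquad|\hat Z-Z|\le1,$$
where $\hat Z=d+1+\xi\cdot\hat S$.

**Step 1: Linear optimisation.** Given a unit vector $e$, visit the points $\xi_j=j\tau e/R$ for $j=0,1,\dots$. Stop at the first one with $\hat Z\ge1/(2\tau)-1$, and return $\hat x(e)=\hat S/\hat Z$.

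At each step $t(\xi_j)$ decreases by an amount between $\tau/R$ and $\tau$, so it enters $[\tau,2\tau]$ within $R/\tau$ steps. By Proposition 2(ii), the procedure stops no later than this. At the stopping point $\xi$ we therefore have $t\ge\tau$ and $\min\{Z,\hat Z\}\ge1/(4\tau)$. The point $\bar x=S/Z$ satisfies
$$
|\hat x-\bar x|\le\frac{|\hat S-S|+|\bar x|\,|\hat Z-Z|}{\hat Z}\le4\tau(1+R),
$$
and
$$
\xi\cdot\bar x=1-\frac{d+1}{Z}\ge1-4(d+1)\tau>0 .
$$
Since $|\xi|h(e)<1$ and $h(e)\le R$, we conclude that
$$
\bar x\in P,\qquad|\hat x(e)-\bar x|\le\delta,\qquad e\cdot\bar x\ge h(e)-\delta. \tag{16}
$$

**Step 2: Finding a vertex.** Given a unit vector $e$, draw $\zeta$ uniformly from $[-b,b]^d$. Put $e'=e+\zeta$ and return $y=\hat x(e'/|e'|)$. Call the draw *good* if $|e'\cdot(v-v')|>\gamma$ for all vertices with $|v-v'|>\rho$.

For each such pair, some coordinate of $v-v'$ has absolute value at least $\rho/\sqrt d$. The inequality therefore fails with probability at most $\gamma\sqrt d/(b\rho)$. By a union bound, the first $m+1$ draws are all good with probability at least $0.99$.

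Consider a good draw, and let the vertex $v^*$ maximise $e'\cdot v$. The point $\bar x$ in (16) has $e'\cdot\bar x\ge h(e')-2\delta$. Write $\bar x$ as a convex combination of vertices. Those at distance more than $\rho$ from $v^*$ receive total weight at most $2\delta/\gamma$. Hence
$$|\bar x-v^*|\le\rho+4R\delta/\gamma=2\rho .$$
Also $e\cdot v^*\ge h(e)-2R|\zeta|\ge h(e)-\rho$. Since $\delta\le\rho$,
$$
|y-v^*|\le3\rho,\qquad e\cdot y\ge h(e)-4\rho. \tag{17}
$$

**Step 3: Building the hull.** Start with a set $W$ consisting of one output of Step 2, and write $h_W(e)=\max_{y\in W}e\cdot y$. If $\operatorname{conv}W$ is full-dimensional, the *test directions* are its outer unit facet normals. Otherwise they are the two unit normals of a hyperplane containing $W$. If some test direction satisfies
$$e\cdot\hat x(e)>h_W(e)+11\rho,$$
apply Step 2 to $e$, add the output to $W$, and repeat. If none does, return $Q=\operatorname{conv}W$.

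When a point is added, (16) gives $h(e)>h_W(e)+10\rho$. By (17), the new point is then more than $6\rho$ away from all previous ones. Distinct points of $W$ thus lie within $3\rho$ of distinct vertices, and the algorithm stops with at most $m$ points.

At termination, (16) gives $h(e)\le h_W(e)+13\rho$ in every test direction. Since $h(e)\ge1>13\rho$, the set $W$ cannot lie in a hyperplane, as one of the two normals would have $h_W(e)\le0$. Hence $(1-13\rho)h(e)\le h_W(e)$ for every facet normal of $Q$, and
$$(1-13\rho)P\subset Q\subset P+3\rho B\subset(1+3\rho)P .$$
By (1), $d_{TV}(P,Q)\le16d\rho=\varepsilon$.

The facets of $\operatorname{conv}W$ are found by examining at most $\binom md\le m^k$ subsets of $W$. The total time is therefore $(m/\varepsilon)^{O(k)}$, and the total probability of failure is at most $0.03$. ∎

### A.6 Theorem 2 (Polytopes satisfying Condition S)

We first evaluate $N$ (Step 1), then estimate the facets (Step 2), and finally bound the error of the output (Step 3).

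Let $m=sd$, which bounds the number of facets, and let $H=4dR$. Set
$$
\gamma=\frac{\varepsilon}{4dH},\qquad n=\left\lceil\frac{100m^2}{\gamma}\right\rceil,\qquad \beta=\frac1{100nm},\qquad \delta=\frac1{100nm^2d},
$$
$$
\rho=\frac{\varepsilon}{8dH},\qquad \tau=\frac{\rho\delta}{4d},\qquad \omega=\frac{\tau^s}{\Gamma},\qquad \Delta=\frac{\omega}{4\Gamma}.
$$
Choose $\eta=\{\varepsilon/(sdK)\}^{O(s^5)}$ so small that Proposition 1(ii) applies and its bound is at most $\omega/2$. With probability at least $0.99$, a sample of size $(sdK/\varepsilon)^{O(s^5)}$ estimates $L$ to accuracy $\eta$. We work on this event.

**Step 1: Evaluating $N$.** Given $x\ne0$, visit the points $y_j=j\Delta x/|x|$ for $j=1,2,\dots$. Stop when $w(y_j)<\omega$ or $|y_j|>R$, and return $\hat N(x)=|x|/|y_j|$.

Suppose that the ray leaves $P$ through a facet with $p_i\ge\beta$. By Proposition 1, the last $y_j$ in $P$ has width at most $\omega/2+\Gamma\Delta<\omega$. Every point with $N\le1-\tau$ has width at least $\omega$. The stopping point therefore satisfies $1-\tau<N(y_j)\le1$. If also $N(x)\le2$, then
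$$
0\le\hat N(x)-N(x)\le4\tau. \tag{18}
$$

**Step 2: Estimating the facets.** Draw $n$ fresh observations. Call an observation $X$ *good* if its ray meets a facet $F_i$ with $p_i\ge\beta$, and
$$|(a_j-a_l)\cdot X|>\delta|a_j-a_l|\qquad\text{for all }j\ne l.$$
By Lemma A.3, all $n$ observations are good with probability at least $1-n(m\beta+m^2d\delta)=0.98$. Further, every facet in $I=\{i:p_i\ge\gamma/m\}$ is met by one of the rays, except with probability at most $m\exp(-n\gamma/m)\le0.01$.

Let $X$ be good. On the closed ball of radius $\delta$ about $X$ we have $a_i\cdot x>a_l\cdot x$ for all $l\ne i$. Thus on this ball $x\neq0$, $N(x)=a_i\cdot x\le2$, and (18) holds. Let $\hat a$ be the vector of difference quotients of $\hat N$ at $X$, with step $\delta$ in each coordinate direction. Then
$$|\hat a-a_i|\le4\sqrt d\,\tau/\delta\le\rho .$$

From the $n$ vectors so obtained, keep a maximal subfamily whose pairwise distances exceed $2\rho$. Its members approximate distinct facets, and every $a_i$ with $i\in I$ lies within $3\rho$ of one of them. Return
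$$Q=\{x:\hat a\cdot x\le1\text{ for all retained }\hat a\}.$$

**Step 3: The error.** For $x\in P$ we have $\hat a\cdot x\le1+\rho R$. In the other direction, let $N_I(x)=\max_{i\in I}a_i\cdot x$. Lemma A.4 gives $|x|\le HN_I(x)$, so every $x\in Q$ satisfies
$$N_I(x)\le1+3\rho|x|\le1+3\rho HN_I(x).$$
Hence
$$(1+\rho R)^{-1}P\subset Q\subset(1-3\rho H)^{-1}P_I .$$
By (1) and the volume bound in Lemma A.4,
$$
d_{TV}(P,Q)\le1-\left(\frac{1-3\rho H}{1+\rho R}\right)^d\exp(-\gamma dH)\le4d\rho H+\gamma dH\le\varepsilon .
$$
The algorithm makes $O(ndR/\Delta)=(sdK/\varepsilon)^{O(s)}$ width comparisons. The total time is therefore $(sdK/\varepsilon)^{O(s^5)}$, and the total probability of failure is at most $0.04$. ∎

### A.7 Corollary 1 (Classes of polytopes)

Each class is affine invariant. By Lemma A.1 and the proof of Theorem 2, it suffices to verify Condition S for its round members.

For Parts (i) and (ii), apply Lemma A.2 to the vectors $a_l$. The dual basis satisfies $u_j\in P$, so $|u_j|\le R$. Also $\max_j|e\cdot u_j|\ge1/d$ for every unit vector $e$. Normalising the $u_j$ gives $K=dR$.

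Each $u_j$ is orthogonal to $d-1$ linearly independent facet normals. In Part (i) this leaves at most $s=k+1$ facets. In Part (ii) the facets come in parallel pairs, which leaves at most $s=2k+2$.

For Part (iii), scale $P_0$ to have inradius $1$ and write $P=TP_0+y$. Comparing inscribed and circumscribed balls shows that the singular values of $T$ lie in $[1/\kappa,R]$. Let $u_1,\dots,u_d$ be the normalised columns of $T$. Each is parallel to all but at most $s$ facets of $P$. For every unit vector $e$,
$$\max_j|e\cdot u_j|\ge\frac{|T^{\top}e|}{\sqrt d\,R}\ge\frac1{\kappa\sqrt d\,R}.$$
Thus Condition S holds with $K=\kappa\sqrt d\,R$. ∎
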